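\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NE}{\operatorname{NE}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corox}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}

\title[Log discrepancies and Picard numbers]{On log discrepancies and the Picard number of singular Fano varieties}
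\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a log terminal Fano variety of pseudo-index $\iota_X$, and let $E$ be a prime divisor over $X$ with centre $Z$ and log discrepancy $A_X(E)$. We prove the sharp inequality $(\iota_X-1)\codim\N_1(Z,X)\leq A_X(E)$. In particular, the generalized Mukai inequality holds with the dimension replaced by the minimal log discrepancy of any point. We also show that a $\Q$-factorial Gorenstein canonical Fano variety of dimension at least three, whose non-terminal locus is finite and non-empty, has Picard number at most two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with the following question: to what extent does a single subvariety, or a single singular point, control the Picard number $\rho_X$ of a complex Fano variety $X$? For a closed subset $Z\subseteq X$, let $\N_1(Z,X)\subseteq \N_1(X)$ be the span of the classes of curves in $Z$, and put
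$$\delta(Z):=\rho_X-\dim_{\mathbb R}\N_1(Z,X).$$

The first answers concern divisors. Following L. Bonavero, F. Campana and J. A. Wi\'sniewski \cite{BCW02}, T. Tsukioka \cite{Tsu06} showed that a divisor of Picard number one in a Fano manifold of dimension at least three forces $\rho_X\leq 3$. C. Casagrande then treated arbitrary prime divisors. Her answer depends on the \emph{pseudo-index} $\iota_X$, the least anti-canonical degree of a rational curve in $X$.

\begin{theo}[{\cite[Theorems 1.1 and 1.2]{Cas12}}]\label{thm:cas}
Let $D$ be a prime divisor in a Fano manifold $X$. Then $\delta(D)\leq 8$. Moreover, $\delta(D)\leq 1$ if $\iota_X=2$, and $\delta(D)=0$ if $\iota_X\geq 3$.
\end{theo}

G. Della Noce \cite{DN14} extended the bounds $3$ and $8$ to Fano varieties subject to the following condition, and P. Montero \cite{Mon16} described those among them which contain a divisor of Picard number one.

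\begin{itemize}
\item[($\dag$)] $X$ has dimension $n\geq 3$, it is $\Q$-factorial, Gorenstein and canonical, and its non-terminal locus is finite.
\end{itemize}

At the other extreme, when $Z$ is a point, the question leads to the generalized Mukai conjecture of \cite{BCDD03}, which has recently been settled.

\begin{theo}[{\cite[Theorem 1.1]{OAI26}}]\label{thm:mukai}
A Fano manifold $X$ of dimension $n$ satisfies $(\iota_X-1)\rho_X\leq n$, with equality only for $(\PP^{\iota_X-1})^{\rho_X}$.
\end{theo}

Singular versions of this inequality were obtained for toric and spherical varieties in \cite{Cas06} and \cite{GHP25}.

Our main result, proved in \S\ref{section:main}, shows that the right-hand side should be read as a log discrepancy. It applies to every prime divisor $E$ \emph{over} $X$, that is, on any normal birational model of $X$. No Gorenstein or $\Q$-factoriality assumption is needed.

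\begin{thmx}\label{thm:main}
Let $X$ be a log terminal Fano variety and let $E$ be a prime divisor over $X$, with centre $Z\subseteq X$ and log discrepancy $A_X(E)$. Then
$$(\iota_X-1)\,\delta(Z)\leq A_X(E).$$
More precisely, if $\delta(Z)>0$ then, whatever the value of $\iota_X$, there is an effective $1$-cycle $B$ on $X$ with rational components such that
\begin{enumerate}
\item the support of $B$ is connected and meets $Z$;
\item the components of $B$ span $\N_1(X)/\N_1(Z,X)$;
\item $-K_X\cdot B\leq A_X(E)+\delta(Z)$.
\end{enumerate}
\end{thmx}

The dimension of $X$ does not appear in the statement. Equality occurs for every rational value $\iota_X>1$ and every value $\delta(Z)\geq 1$ (Example \ref{ex:sharp}). The following consequences are derived in \S\ref{section:consequences}. The first one bounds the Picard number in terms of the pseudo-index and of any one germ of $X$.

\begin{corox}\label{cor:mld}
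Let $X$ be a log terminal Fano variety. For every closed point $x\in X$,
$$(\iota_X-1)\,\rho_X\leq \mld_x(X).$$
\end{corox}

A smooth point has minimal log discrepancy $n$, so we recover the inequality of Theorem \ref{thm:mukai}, without Gromov--Witten theory. A singular point can give much more. For instance, if $\iota_X\geq 2$ and some point has $\mld_x(X)<2$, then $\rho_X=1$ in every dimension.

The second consequence carries the last part of Theorem \ref{thm:cas} to every codimension.

\begin{corox}\label{cor:sub}
Let $X$ be a log terminal Fano variety with $\iota_X>1$.
\begin{enumerate}
\item If $Z\not\subseteq\Sing(X)$ is a subvariety, then $(\iota_X-1)\delta(Z)\leq\codim_X Z$. In particular, $\rho_X\leq 1+\codim_XZ/(\iota_X-1)$ if $Z$ has Picard number one.
\item If $X$ maps onto a projective variety $Y$, then $(\iota_X-1)\rho_Y\leq\dim Y$.
\end{enumerate}
\end{corox}

When $\iota_X\leq 1$, Theorem \ref{thm:main} does not bound $\delta(Z)$. In particular, we do not obtain a linear bound for the Picard number of all Fano manifolds. In the Gorenstein case the theorem shows that curves of degree one are the only obstruction.

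\begin{corox}\label{cor:lines}
In Theorem \ref{thm:main}, assume that $X$ is Gorenstein. Then $\N_1(X)$ is spanned by $\N_1(Z,X)$, by rational curves of anti-canonical degree one, and by at most $A_X(E)$ further rational curves.
\end{corox}

Under condition $(\dag)$, a non-terminal point bounds the Picard number even in the presence of such curves. We prove this in \S\ref{section:dag} by a separate argument, based on \cite{DN14} and \cite{Mon16}.

\begin{thmx}\label{thm:dag}
Let $X$ be a Fano variety satisfying $(\dag)$. If $\rho_X\geq 3$, then $X$ is terminal.
\end{thmx}

Let us outline the proof of Theorem \ref{thm:main}. We consider maps $f$ from $\PP^1$ to a resolution of $X$ which send $\infty$ to a very general point and $0$ into $E$. The line bundles that are numerically trivial on $Z$ provide $\delta(Z)$ nowhere vanishing quantities attached to $f$. We make all of them tend to zero. By Krull's theorem this costs at most $\delta(Z)$ parameters, and it forces a cycle $B$ satisfying (1) and (2) to break off at $0$. On the other hand, breaking off $B$ costs at least $-K_X\cdot B-A_X(E)$ parameters.

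The closest earlier work is \cite{OAI26}. From its \S 3 we take the idea of writing curves through a very general point as tuples of polynomials, and of counting parameters after forgetting the components that break off. That compactification goes back to quasi-map spaces \cite{Giv96}. The count of parameters in the presence of a boundary is in the spirit of \cite{KMc99}, and the reading of log discrepancies as codimensions comes from the theory of arc spaces \cite{EMY03}. Relations between discrepancies and degrees of rational curves appear in the work of V. V. Shokurov \cite{Sho02} and of C. Li and Z. Zhou \cite{LZ25}. The existence of the curves we start from rests on recent preprints, recalled in Theorems \ref{thm:xu} and \ref{thm:strong}.

\section{Notation and preliminary results}

Varieties are irreducible and defined over $\mathbb C$, and we follow the terminology of \cite{KM98}. A Fano variety is a normal projective variety of positive dimension such that $-K_X$ is $\Q$-Cartier and ample. If $\mu:Y\to X$ is a resolution and $E\subseteq Y$ is a prime divisor, its centre is $\mu(E)$ and its log discrepancy is $A_X(E)=1+\ord_E(K_Y-\mu^*K_X)$. Thus $X$ is log terminal when all log discrepancies are positive, and $\mld_x(X)$ is the least log discrepancy of a divisor with centre $\{x\}$.

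A non-constant morphism $f:\PP^1\to U$ to a smooth quasi-projective variety is \emph{free} (resp.\ \emph{very free}) if $f^*T_U$ is nef (resp.\ ample). We use the following standard facts \cite[II.3 and II.7]{Kol96}. Evaluation at one point of $\PP^1$ is smooth at a free curve, and evaluation at two distinct points is smooth at a very free curve. Hence a general deformation of a free curve avoids a given closed subset of codimension at least two, and is transverse to a given smooth divisor. The sum of the classes of two free curves is the class of a free curve.

\begin{theo}[{\cite{Xu26}; see also \cite[Corollary 6.2]{CT26}}]\label{thm:xu}
The smooth locus of a log terminal Fano variety contains a very free curve.
\end{theo}

\begin{theo}[{\cite[Theorem 1.1]{VF26}}]\label{thm:strong}
If a smooth quasi-projective variety contains a very free curve, then it contains one through each of its points.
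\end{theo}

We first check that free curves exist in sufficiently many numerical classes.

\begin{lemm}\label{lem:span}
Let $X$ be a log terminal Fano variety and let $U\subseteq X_{\reg}$ be open, with $\codim_X(X\setminus U)\geq 2$. The classes of free curves in $U$ are not contained in a finite union of proper subspaces of $\N_1(X)$.
\end{lemm}

\begin{proof}
These classes are closed under addition, so it suffices to show that they span $\N_1(X)$. Let $L$ be a Cartier divisor which is not numerically trivial. We look for a free curve in $U$ of non-zero $L$-degree. After changing its sign, we may assume that $L$ is not pseudo-effective.

For small rational $\varepsilon>0$ the divisor $\varepsilon L-K_X$ is ample, so there is a klt pair $(X,\Theta)$ with $K_X+\Theta\sim_\Q\varepsilon L$. We pass to a small $\Q$-factorialization and run a $(K+\Theta)$-MMP ending with a Mori fibre space $X'\to T$, by \cite[Corollaries 1.4.3 and 1.3.3]{BCHM10}. The transform $-L'$ is ample over $T$. The transform $\Theta'$ is effective, hence nef over $T$. Therefore a general fibre $F$ is a log terminal Fano variety.

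The map $X\dashrightarrow X'$ extracts no divisor. So there is a closed subset $W\subseteq X'$ of codimension at least two whose complement is identified with an open subset of $U$. Since $F$ is general, $F\cap W$ has codimension at least two in $F$, and Theorem \ref{thm:xu} gives a free curve in $F\setminus W$. The normal bundle of $F\setminus W$ is trivial, so this curve is free in $U$. Its $L$-degree is negative.
\end{proof}

Next, we bound the dimension of families of curves through a very general point.

\begin{lemm}\label{lem:count}
Let $Y$ be a smooth projective variety of dimension $n$, let $\Delta$ be a reduced simple normal crossing divisor, and let $x\in Y\setminus\Delta$ be very general. Denote by $H_{k,s}$ the set of morphisms $g:\PP^1\to Y$ such that
$$g(\infty)=x,\qquad -(K_Y+\Delta)\cdot g=k,\qquad \#\big(g^{-1}(\Delta)\setminus\{0\}\big)=s.$$
Then $H_{k,s}$ is a countable union of locally closed subvarieties of $\Hom(\PP^1,Y)$ of dimension at most $k+s$.
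\end{lemm}

\begin{proof}
Let $N_{k,s}$ be the reduced locally closed subscheme of $\Hom(\PP^1,Y)$ defined by $-(K_Y+\Delta)\cdot g=k$ and $\#g^{-1}(\Delta)=s$. Let $N$ be an irreducible component on which $g\mapsto g(\infty)$ is dominant. We claim that $\dim N\leq n+k+s$.

For $g\in N$ general, consider the subsheaf
$$\mathcal T:=g^*T_Y(-\log\Delta)+dg(T_{\PP^1})\subseteq g^*T_Y.$$
The differential $dg$ sends vector fields vanishing at the $s$ points of $g^{-1}(\Delta)$ into $g^*T_Y(-\log \Delta)$. Hence $\deg\mathcal T\leq k+s$.

Near the general point $g$, these $s$ points vary holomorphically and the contact orders are constant. So, near such a point $q$, a local equation of a component of $\Delta$ pulls back under a deformation $g_t$ in $N$ to $(z-q(t))^{m}u(z,t)$, where $u$ is a unit. It follows that $\partial_tg_t+q'(t)\,\partial_zg_t$ is logarithmic along $\Delta$. Thus $T_gN\subseteq H^0(\PP^1,\mathcal T)$. By generic smoothness these sections generate $\mathcal T$ at $\infty$. Therefore $\mathcal T$ is nef and $h^0(\mathcal T)=n+\deg\mathcal T$, which proves the claim.

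There are countably many components in all. Since $x$ is very general, the subset $N_{k,s}^x\subseteq N_{k,s}$ defined by $g(\infty)=x$ has dimension at most $k+s$, for all $k$ and $s$. Finally,
$$H_{k,s}=\{g\in N^x_{k,s}\mid g(0)\notin\Delta\}\cup\{g\in N^x_{k,s+1}\mid g(0)\in\Delta\}.$$
The second set is nowhere dense in $N^x_{k,s+1}$, because $g$ is a limit of translates $g(z+c)$ with $g(c)\notin\Delta$.
\end{proof}

The last preliminary result is a version of Krull's principal ideal theorem for numerically trivial line bundles.

\begin{lemm}\label{lem:krull}
Let $L_1,\dots,L_\delta$ be numerically trivial line bundles on a projective variety $Z$. Let $\mathbb V$ be the total space of $L_1\oplus\dots\oplus L_\delta$, with zero section $Z\subseteq\mathbb V$. Let $\Omega$ be a quasi-projective variety, let $\Gamma\subseteq\Omega\times\mathbb V$ be a closed subvariety, and let $\pr$ be the projection to $\Omega$. If $\Gamma_0:=\Gamma\cap(\Omega\times Z)$ is non-empty, then
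$$\dim\pr(\Gamma_0)\geq\dim\pr(\Gamma)-\delta.$$
\end{lemm}

\begin{proof}
Suppose first that the $L_i$ are torsion, the ground field being any algebraically closed field. Trivializations of powers of the $L_i$ give a finite morphism $\mathbb V\to Z\times\A^\delta$. We obtain a proper morphism $\psi:\Omega\times\mathbb V\to\Omega\times\A^\delta$ with $\psi^{-1}(\Omega\times\{0\})=\Omega\times Z$ as sets. Then $\pr(\Gamma_0)$ is identified with $\psi(\Gamma)\cap(\Omega\times\{0\})$. This is a non-empty subset cut out by $\delta$ equations in the variety $\psi(\Gamma)$, whose dimension is at least $\dim\pr(\Gamma)$. Krull's theorem gives the result.

In general, we spread out the data over a finitely generated subring of $\mathbb C$. After shrinking its spectrum, all the hypotheses and both dimensions are preserved on geometric fibres. For numerical triviality, this holds because a power of each $L_i$ is algebraically equivalent to zero. Over $\overline{\mathbb F}_p$, a numerically trivial line bundle on a projective variety is torsion \cite[Lemma 2.16]{Kee99}, and the first case applies.
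\end{proof}

\section{Study of the degenerations of based curves}\label{section:degenerations}

In this section $X$ is a log terminal Fano variety and $x\in X_{\reg}$ is a point. We embed $X\subseteq\PP^N$ by a very ample divisor $-rK_X$, in such a way that $x=[1:0:\dots:0]$. We write $z$ for the coordinate on $\A^1=\PP^1\setminus\{\infty\}$.

A \emph{based curve} is a morphism $f:\PP^1\to X$ with $f(\infty)=x$, possibly constant. Let $\A_b$ be the affine space of tuples $Q=(Q_0,\dots,Q_N)$ of polynomials in $z$, with $Q_0$ monic of degree $b$ and $\deg Q_i<b$ for $i>0$. A based curve $f$ of degree $b$ in $\PP^N$ is given by a unique tuple $Q_f\in\A_b$, and this tuple has no common zero.

\begin{defi}
Let $L$ be a line bundle on $X$, with a chosen basis $e$ of the fibre $L_x$. Let $f$ be a based curve and put $\ell=\deg f^*L$. There is a unique rational section $s_L(f)$ of $f^*L$ with divisor $\ell\cdot\infty$ such that $z^\ell s_L(f)$ takes the value $e$ at $\infty$. We set
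$$\theta_L(f):=s_L(f)(0)\in L_{f(0)}\setminus\{0\}.$$
\end{defi}

This construction is compatible with tensor products. It is also algebraic in families. Indeed, for a family $F:\PP^1\times T\to X$ of based curves over a variety $T$, the bundle $F^*L(-\ell\cdot\infty)$ is pulled back from $T$, and $e$ trivializes it along $\{\infty\}\times T$.

\begin{defi}
A \emph{degeneration} is a morphism $t\mapsto Q(t)$ from a smooth pointed curve $(T,o)$ to $\A_b$ such that, for $t\neq o$, the tuple $Q(t)$ is that of a based curve $f_t$.
\end{defi}

A degeneration defines a rational map $F:\PP^1\times T\dashrightarrow X$. The common zeros of the polynomials are isolated in $\A^1\times T$, so they are exactly the points of indeterminacy of $F$. We resolve them by a sequence of blow-ups $\pi:S\to\PP^1\times T$ over these points, and obtain a morphism $h:S\to X$. The fibre of $S$ over $o$ is
$$S_o=C+\sum_{q\in\A^1}\Theta_q,$$
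where $C$ is the strict transform of $\PP^1\times\{o\}$ and $\Theta_q$ is the part contracted to $(q,o)$. We call $g:=h|_C$ the \emph{main curve} and $B_q:=h_*\Theta_q$ the \emph{bubble} at $q$.

The main curve is a based curve. Each bubble has rational components and connected support, and $B_q\neq 0$ exactly when $F$ is not defined at $(q,o)$. Thus
\begin{equation}\label{eq:limit}
Q(o)=G\cdot Q_g\qquad\text{and}\qquad [f_t]=[g]+\sum_q[B_q]\ \text{ in }\N_1(X),
\end{equation}
where $G$ is a monic polynomial whose zeros are the points $q$ with $B_q\neq0$.

The map $t\mapsto f_t(0)$ extends to a morphism $\sigma:T\to X$. If $B_0\neq0$, its support contains $\sigma(o)$. We regard $\theta_L(f_t)$ as a rational section of $\sigma^*L$.

\begin{lemm}\label{lem:theta}
For every degeneration, the following hold.
\begin{enumerate}
\item There is a rational linear combination $\gamma$ of the components of $B_0$ such that $\ord_o\theta_L(f_t)=-L\cdot\gamma$ for every line bundle $L$.
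\item If $B_0=0$, then $\theta_L(f_t)$ tends to $\theta_L(g)\prod_{q\neq 0}(-q)^{-L\cdot B_q}$ as $t\to o$.
\end{enumerate}
\end{lemm}

\begin{proof}
The sections $s_L(f_t)$ form a rational section $s$ of $h^*L$. Its divisor is $\ell\cdot(\{\infty\}\times T)+R$, with $R$ supported on $S_o$. The section $z^\ell s$ is a non-zero constant along $\{\infty\}\times T$, so $C$ does not occur in $R$. Hence $R=\sum_qR_q$, where $R_q$ is supported on $\Theta_q$. On each component of $\Theta_q$, the divisors $R_q$ and $h^*L$ have the same degree.

Suppose that $L$ has degree zero on all the components of $B_0$. The intersection form on the components of $\Theta_0$ is negative definite, so $R_0=0$. Restricting $s$ to the strict transform of $\{0\}\times T$, we get $\ord_o\theta_L(f_t)=0$. Since $L\mapsto\ord_o\theta_L(f_t)$ is a homomorphism $\Pic(X)\to\mathbb Z$, this proves (1).

From $R_q\cdot S_o=0$ we get $R_q\cdot C=-R_q\cdot\Theta_q=-L\cdot B_q$. Comparing divisors and leading terms at $\infty$, we find
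$$s|_C=s_L(g)\prod_q(z-q)^{-L\cdot B_q}.$$
If $B_0=0$, evaluation at $z=0$ gives (2).
\end{proof}

The main curve may pass through the singular locus of $X$, and the bubbles may have degree less than one. The next lemma shows that these two fractional contributions add up to an integer.

Let $\mu:Y\to X$ be a resolution, and let $\Delta=\sum\Delta_j$ be a reduced simple normal crossing divisor containing the exceptional locus, with $x\notin\mu(\Delta)$. Then
\begin{equation}\label{eq:crepant}
K_Y+\Delta=\mu^*K_X+\sum_jA_X(\Delta_j)\Delta_j.
\end{equation}
Let $\tilde g:\PP^1\to Y$ be the lift of the main curve. For $q\in\A^1$ we put
$$w_q:=-K_X\cdot B_q+\sum_jA_X(\Delta_j)\ord_q(\tilde g^*\Delta_j).$$
Since $X$ is log terminal and Fano, $w_q\geq0$, and $w_q>0$ exactly when $B_q\neq0$ or $\tilde g(q)\in\Delta$. By \eqref{eq:limit} and \eqref{eq:crepant},
\begin{equation}\label{eq:degree}
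-(K_Y+\Delta)\cdot\tilde g=-K_X\cdot f_t-\sum_qw_q.
\end{equation}

\begin{lemm}\label{lem:integer}
Assume that $F(z,t)\in X_{\reg}$ for all $(z,t)$ near $(q,o)$ with $t\neq o$. Then $w_q$ is an integer.
\end{lemm}

\begin{proof}
We represent $K_X$ and $K_Y$ by the divisors of a rational top form which is regular and non-zero at $x$. Then $h^*K_X$ is a $\Q$-divisor on $S$ not containing $C$. Put $P:=\pi_*h^*K_X$. The generic point of each component of $P$ through $(q,o)$ is mapped to $X_{\reg}$, where $K_X$ is Cartier. So $P$ has integral coefficients near $(q,o)$, and its local intersection number $\nu$ with $\PP^1\times\{o\}$ at that point is an integer.

Over a neighbourhood of $(q,o)$, write $h^*K_X=\pi^*P+P'$ with $P'$ supported on $\Theta_q$. Then
$$\ord_q(g^*K_X)=\nu+P'\cdot C\qquad\text{and}\qquad K_X\cdot B_q=P'\cdot\Theta_q=-P'\cdot C.$$
Hence $\ord_q(g^*K_X)+K_X\cdot B_q=\nu$. By \eqref{eq:crepant}, we conclude that
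$$w_q=\ord_q\tilde g^*(K_Y+\Delta)-\nu\in\mathbb Z.$$
\end{proof}

\section{The main inequality}\label{section:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $a=A_X(E)$ and $\delta=\delta(Z)$. We may assume that $\delta>0$. It is enough to construct $B$: it then has at least $\delta$ components, so that $\iota_X\delta\leq a+\delta$.

We choose a resolution $\mu:Y\to X$ on which $E$ appears, as follows. It is the blow-up of an ideal $I$ whose zero set has codimension at least two and contains $\Sing(X)$, and the union $\Delta$ of $E$ and of the zero set of $I\OO_Y$ is a simple normal crossing divisor. Let $U\subseteq X$ be the complement of the zero set of $I$, which we also view as an open subset of $Y$. Let $U'\subseteq Y$ be the complement of the exceptional divisors other than $E$. Thus $U\subseteq U'$, with equality if $E$ is not exceptional.

\medskip
\emph{Step 1: choice of the line bundles.}
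As $-K_X$ is ample, curves of anti-canonical degree at most $a+\delta$ lie in finitely many numerical classes. Call a subspace of $\N_1(X)$ \emph{bad} if it is proper and spanned by $\N_1(Z,X)$ together with some of these classes, possibly none. There are finitely many bad subspaces. By Lemma \ref{lem:span}, there is a free curve in $U$ whose class $\beta$ lies in none of them.

Take a small open rational simplicial cone around the image of $\beta$ in $\N_1(X)/\N_1(Z,X)$. Its facets give line bundles $L_1,\dots,L_\delta$ on $X$, numerically trivial on $Z$, such that
\begin{equation}\label{eq:cone}
\mathcal C:=\{\gamma\in\N_1(X)\mid L_i\cdot\gamma<0\text{ for all }i\}
\end{equation}
contains $\beta$ and meets no bad subspace. Let $\mathbb V$ be the total space of $\bigoplus_iL_i|_Z$.

\medskip
\emph{Step 2: the family of curves.}
By Theorem \ref{thm:xu}, $U$ contains a very free curve. By Theorem \ref{thm:strong}, there is a very free curve $f_0$ in $U'$ through a point of $E$. We have $E\cdot f_0>0$; if $f_0$ is contained in $E$, this holds because $f_0^*\OO_Y(E)$ is a quotient of an ample bundle. After deforming and reparametrizing $f_0$, we may assume that
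\begin{itemize}
\item $f_0$ is transverse to $E$, and $f_0(0)\in E$;
\item $x:=f_0(\infty)$ is very general in the sense of Lemma \ref{lem:count} for $(Y,\Delta)$;
\item $x$ lies in the open set swept out by the free curves of class $\beta$ in $U$.
\end{itemize}
We apply \S\ref{section:degenerations} with this point $x$, and identify a based curve with its lift to $Y$.

If $E$ is exceptional, put $m=E\cdot f_0$. Otherwise $a=1$, and we put $m=1$. Let $d=-K_X\cdot([f_0]+\beta)$ and $b=rd$. Let $\mathcal M$ be the space of pairs $(f,p)$, with $p=(p_2,\dots,p_m)\in\A^{m-1}$, such that
\begin{itemize}
\item $f:\PP^1\to U'$ is very free, $f(\infty)=x$, $f(0)\in E$ and $-K_X\cdot f=d$;
\item if $E$ is exceptional, then $f^*E$ is the reduced divisor $\{0,p_2,\dots,p_m\}$ of degree $m$.
\end{itemize}
The degrees of $f$ on $\mu^*K_X$ and on all exceptional divisors are fixed, so $\mathcal M$ is of finite type. We have $-K_Y\cdot f=d-m(a-1)$. This is the dimension at $f$ of the smooth space of maps sending $\infty$ to $x$, and evaluation at $0$ is smooth there. Therefore $\mathcal M$ is smooth of pure dimension
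\begin{equation}\label{eq:dim}
D=d-1-m(a-1).
\end{equation}
We shall see in Step 3 that it is non-empty.

Let $c=\ord_E(I)$, and let $J\subseteq\OO_{\PP^N}$ be the inverse image of $I$. Let $\Omega\subseteq\A_b\times\A^{m-1}$ be the open set of pairs $(Q,p)$ such that $0,p_2,\dots,p_m$ are distinct and, for each $i\geq 2$,
\begin{equation}\label{eq:open}
Q(p_i)\neq(0,\dots,0)\qquad\text{and}\qquad\ord_{p_i}(Q^*J)\leq c.
\end{equation}
The map $(f,p)\mapsto(Q_f,p)$ is an injective morphism $\mathcal M\to\Omega$. Let $\Gamma\subseteq\Omega\times\mathbb V$ be the closure of the image of
$$\mathcal M\longrightarrow\Omega\times\mathbb V,\qquad(f,p)\longmapsto\big(Q_f,\,p,\,\theta_{L_1}(f),\dots,\theta_{L_\delta}(f)\big),$$
and put $\Gamma_0=\Gamma\cap(\Omega\times Z)$.

\medskip
\emph{Step 3: $\Gamma_0$ is non-empty.}
For all but finitely many $q\in\A^1\setminus\{0\}$, the point $f_0(q)$ lies on a free curve of class $\beta$ in $U$. Attaching this curve to $f_0$ at $q$, we get a morphism $h_0$ to $U'$ from the special fibre of the blow-up of $\PP^1\times\A^1$ at $(q,0)$. Since $f_0$ is very free and the attached curve is free,
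$$H^1\big(h_0^*T_Y(-0-\infty)\big)=0.$$
By \cite[II.1.7]{Kol96}, after an \'etale base change $h_0$ extends to a family of maps $f_t$ to $U'$ with $f_t(0)=f_0(0)$ and $f_t(\infty)=x$. By semicontinuity the general $f_t$ is very free. If $E$ is exceptional, the attached curve does not meet it. So $f_t$ meets $E$ transversally in $m$ points, which tend to those of $f_0^*E$.

We have obtained a degeneration of members of $\mathcal M$ with main curve $f_0$ and a single bubble, at $q$ and of class $\beta$. Let $p^0\in\A^{m-1}$ list the non-zero points of $f_0^*E$ when $E$ is exceptional. By \eqref{eq:limit} and Lemma \ref{lem:theta}(2), $\Gamma$ contains
$$\Big((z-q)^{-rK_X\cdot\beta}\,Q_{f_0},\ p^0,\ \big((-q)^{-L_i\cdot\beta}\,\theta_{L_i}(f_0)\big)_{1\leq i\leq\delta}\Big).$$
All the exponents $-L_i\cdot\beta$ are positive. As $q\to0$, these points converge to a point of $\Omega\times Z$, which belongs to $\Gamma_0$.

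Each component of $\Gamma$ projects onto a subset of $\Omega$ of dimension $D$. By Lemma \ref{lem:krull},
\begin{equation}\label{eq:lower}
\dim\pr(\Gamma_0)\geq D-\delta.
\end{equation}

\medskip
\emph{Step 4: choice of a degeneration.}
For integers $k$ and $s,s'\geq0$, let $\Omega_{k,s,s'}$ be the set of points $(G\cdot Q_g,p)\in\Omega$ such that
\begin{itemize}
\item $g$ is a based curve whose lift $\tilde g$ belongs to $H_{k,s}$;
\item each $p_i$ lies in $\tilde g^{-1}(\Delta)$;
\item $G$ is monic and has $s'$ distinct zeros outside $\tilde g^{-1}(\Delta)\cup\{0\}$.
\end{itemize}
The curve $g$ and these $s'$ zeros determine the point up to finitely many choices. By Lemma \ref{lem:count}, $\Omega_{k,s,s'}$ is a countable union of constructible sets of dimension at most $k+s+s'$.

Since $\mathbb C$ is uncountable, \eqref{eq:lower} gives a point $\xi\in\Gamma_0$ such that
\begin{equation}\label{eq:general}
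\pr(\xi)\in\Omega_{k,s,s'}\quad\Longrightarrow\quad k+s+s'\geq D-\delta.
\end{equation}
We choose a smooth pointed curve $(T,o)$ and a family $(f_t,p(t))\in\mathcal M$, for $t\neq o$, whose image in $\Gamma$ tends to $\xi$. This is a degeneration. Let $g$ be its main curve, and let $B_q$ and $w_q$ be as in \S\ref{section:degenerations}. We will show that $B:=B_0$ has the required properties.

\medskip
\emph{Step 5: the degree of $B$.}
Let $\Sigma=\{q\neq0\mid w_q>0\}$. We claim that
\begin{equation}\label{eq:w}
\sum_{q\in\Sigma}(w_q-1)\geq(m-1)(a-1).
\end{equation}

Consider first $q=p_i(o)$, with $i\geq2$. By \eqref{eq:open}, the map $F$ is defined at $(q,o)$. Since $f_t(p_i(t))\in E$ for $t\neq o$, the pull-back of $I$ by $F$ is contained in the ideal $(z-p_i(t))^c$. Its restriction to $t=o$ has order at most $c$ at $q$, again by \eqref{eq:open}. So the two ideals agree near $(q,o)$. By the universal property of the blow-up, $F$ lifts to $Y$ near this point, and hence $\tilde g(q)\in E$. Thus $q\in\Sigma$ and $w_q\geq a$.

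Now let $q\in\Sigma$ be different from the $m-1$ distinct points $p_i(o)$. For $t\neq o$, the curve $f_t$ leaves $U$ at most at $0,p_2(t),\dots,p_m(t)$. Lemma \ref{lem:integer} then shows that the positive number $w_q$ is an integer, so $w_q\geq1$. This proves \eqref{eq:w}.

By \eqref{eq:limit}, \eqref{eq:degree} and the fact that $\tilde g(p_i(o))\in E$, the point $\pr(\xi)$ lies in a set $\Omega_{k,s,s'}$ with
$$k=d-\sum_qw_q\qquad\text{and}\qquad s+s'=\#\Sigma.$$
From \eqref{eq:general} and \eqref{eq:w} we obtain
$$D-\delta\leq d-w_0-\sum_{q\in\Sigma}(w_q-1)\leq d-w_0-(m-1)(a-1).$$
Substituting \eqref{eq:dim}, we find $w_0\leq a+\delta$. Since $-K_X\cdot B\leq w_0$, assertion (3) follows.

\medskip
\emph{Step 6: the classes of the components of $B$.}
The point $\xi$ lies on the zero section, so $\ord_o\theta_{L_i}(f_t)>0$ for all $i$. By Lemma \ref{lem:theta}(1), a linear combination of the components of $B$ belongs to the cone $\mathcal C$ of \eqref{eq:cone}. In particular $B\neq0$, and its support is connected and contains the limit of $\mu(f_t(0))\in Z$. This is (1).

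Let $W$ be the span of $\N_1(Z,X)$ and of the components of $B$. These components have degree at most $a+\delta$, so $W$ is either bad or equal to $\N_1(X)$. As $W$ meets $\mathcal C$, it is not bad. This is (2).
\end{proof}

\section{Consequences and examples}\label{section:consequences}

\begin{proof}[Proof of Corollary \ref{cor:mld}]
We have $\delta(\{x\})=\rho_X$. Apply Theorem \ref{thm:main} to all the divisors with centre $\{x\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sub}]
In (1) we may assume that $Z\neq X$. Since $X$ is smooth at the generic point of $Z$, blowing up $Z$ gives a divisor with centre $Z$ and log discrepancy $\codim_XZ$.

For (2), let $Z$ be a component of a general fibre. It meets $X_{\reg}$ and has codimension $\dim Y$. The surjection $\N_1(X)\to\N_1(Y)$ vanishes on $\N_1(Z,X)$. Hence $\rho_Y\leq\delta(Z)$, and we conclude by (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lines}]
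Choose components $C_1,\dots,C_\delta$ of $B$ which form a basis of $\N_1(X)/\N_1(Z,X)$. Then
$$\sum_{i=1}^\delta(-K_X\cdot C_i-1)\leq A_X(E).$$
The terms are non-negative integers, so at most $A_X(E)$ of them are non-zero.
\end{proof}

\begin{exem}\label{ex:sharp}
Let $u\geq2$ and $v\geq1$, and let $C=\PP(1^u,v)$ be the cone over the $v$-th Veronese embedding of $\PP^{u-1}$. Here $-K_C=\OO_C(u+v)$, and the ample Cartier divisor $\OO_C(v)$ has degree one on the rulings. Thus $\iota_C=1+u/v$. The blow-up $\widetilde C$ of the vertex is smooth, and its exceptional divisor has log discrepancy $u/v$.

Let $X=C^\delta\times\PP^M$, where $\delta\geq 1$ and either $M=0$ or $M\geq u/v$. Then $\iota_X=1+u/v$. In $\widetilde C^\delta\times\PP^M$, blow up the intersection of the $\delta$ exceptional divisors, and call $E$ the resulting divisor. Its centre is $Z=\{\mathrm{vertex}\}^\delta\times\PP^M$, so that $\delta(Z)=\delta$ and
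$$A_X(E)=\delta\,u/v=(\iota_X-1)\,\delta(Z).$$
So Theorem \ref{thm:main} is sharp. The case $M=0$ gives equality in Corollary \ref{cor:mld}, with $\mld_x(X)=\dim X/v$. The case $v=1$ gives equality in Corollary \ref{cor:sub}.
\end{exem}

\section{The case of varieties satisfying $(\dag)$}\label{section:dag}

In this section we show that a non-terminal point produces a divisor of Picard number one. We use the following three results.

\begin{theo}\label{thm:recall}
Let $X$ be a projective variety satisfying $(\dag)$.
\begin{enumerate}
\item A birational $K_X$-negative extremal contraction whose fibres have dimension at most one is divisorial \cite[Theorem 2.2]{DN14}.
\item If $X$ is Fano and some prime divisor $F\subseteq X$ has $\dim_{\mathbb R}\N_1(F,X)=1$, then $\rho_X\leq3$ \cite[Remark 5.5]{DN14}.
\item If in \textup{(2)} we have $\rho_X=3$, then $X$ has a contraction all of whose fibres are one-dimensional \cite[Theorem A and its proof]{Mon16}.
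\end{enumerate}
\end{theo}

Let $X$ be a Fano variety satisfying $(\dag)$, with a non-terminal point $x$. Let $\tau:X'\to X$ be a $\Q$-factorial terminalization \cite[Corollary 1.4.3]{BCHM10}. Then $K_{X'}=\tau^*K_X$, the variety $X'$ satisfies $(\dag)$, and $\NE(X')$ is rational polyhedral. The exceptional divisors of $\tau$ are mapped to points, and at least one of them is mapped to $x$.

Since $X$ is $\Q$-factorial, there is an effective $\tau$-exceptional divisor whose opposite is $\tau$-ample. Let $D$ be its part over $x$. Then $-D$ is $\tau$-nef and $D$ has support $\tau^{-1}(x)$.

\begin{lemm}\label{lem:ray}
Let $R\subseteq\NE(X')$ be an extremal ray with $D\cdot R>0$, and let $F$ be the union of its curves. Then $\tau(F)$ is either $X$ or a prime divisor, and $\dim_{\mathbb R}\N_1(\tau(F),X)=1$.
\end{lemm}

\begin{proof}
The ray $R$ is not contracted by $\tau$, so it is $K_{X'}$-negative. Its contraction $\varphi_R$ is finite on $D$, because all curves in $D$ are contracted by $\tau$. Every curve of $R$ meets $D$, so the fibres of $\varphi_R$ have dimension at most one. By Theorem \ref{thm:recall}(1), $F$ is $X'$ or a prime divisor. It contains $K_{X'}$-negative curves, so it is not $\tau$-exceptional.

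Since $F\cap D$ maps onto $\varphi_R(F)$, we have $\N_1(F,X')\subseteq\N_1(D,X')+\mathbb RR$. Applying $\tau_*$, we see that $\N_1(\tau(F),X)$ is spanned by $\tau_*R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dag}]
Suppose that $\rho_X\geq3$ and that $X$ has a non-terminal point $x$. Some extremal ray of $X'$ is positive on the effective divisor $D$. By Lemma \ref{lem:ray}, $X$ contains a prime divisor whose curves span a line in $\N_1(X)$. Theorem \ref{thm:recall} gives $\rho_X=3$ and a contraction $\varphi:X\to T$ with one-dimensional fibres.

Take a component through $x$ of the fibre $\varphi^{-1}(\varphi(x))$. Its strict transform is positive on $D$ and is contracted by $\varphi\circ\tau$. So there is an extremal ray $R$ contracted by $\varphi\circ\tau$ with $D\cdot R>0$. All its curves meet $D$, and therefore lie over $\varphi(x)$. By Lemma \ref{lem:ray}, the fibre $\varphi^{-1}(\varphi(x))$ has dimension at least $n-1\geq2$, a contradiction.
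\end{proof}

\begin{exem}
The bound in Theorem \ref{thm:dag} is optimal in every dimension $n\geq3$. The cone $\PP(1^n,n)$ is $\Q$-factorial, Gorenstein and canonical, and its vertex is its only singular point. This point is not terminal. Let $X$ be the blow-up of the codimension two subvariety defined by one variable of weight $1$ and the variable of weight $n$; it does not contain the vertex. Let $F$ be the exceptional divisor and $H$ the pull-back of $\OO(n)$. The divisors $H$ and $H-F$ are nef and not proportional, so $-K_X=2H-F$ is ample. Thus $X$ is a non-terminal Fano variety satisfying $(\dag)$, with $\rho_X=2$.
\end{exem}

\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. D. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BCW02]{BCW02} L. Bonavero, F. Campana and J. A. Wi\'sniewski, \emph{Vari\'et\'es complexes dont l'\'eclat\'ee en un point est de Fano}, C. R. Math. Acad. Sci. Paris 334 (2002).

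\bibitem[BCDD03]{BCDD03} L. Bonavero, C. Casagrande, O. Debarre and S. Druel, \emph{Sur une conjecture de Mukai}, Comment. Math. Helv. 78 (2003).

\bibitem[Cas06]{Cas06} C. Casagrande, \emph{The number of vertices of a Fano polytope}, Ann. Inst. Fourier 56 (2006).

\bibitem[Cas12]{Cas12} C. Casagrande, \emph{On the Picard number of divisors in Fano manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[CT26]{CT26} J.-C. Chen and H.-H. Tseng, \emph{Rational curves on Campana orbifolds}, arXiv:2611.15191.

\bibitem[DN14]{DN14} G. Della Noce, \emph{On the Picard number of singular Fano varieties}, Int. Math. Res. Not. (2014).

\bibitem[EMY03]{EMY03} L. Ein, M. Musta\c{t}\u{a} and T. Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. 153 (2003).

\bibitem[GHP25]{GHP25} G. Gagliardi, J. Hofscheier and H. Pearson, \emph{The generalised Mukai conjecture for spherical varieties}, preprint, 2025.

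\bibitem[Giv96]{Giv96} A. Givental, \emph{Equivariant Gromov--Witten invariants}, Int. Math. Res. Not. (1996).

\bibitem[Kee99]{Kee99} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. 149 (1999).

\bibitem[KMc99]{KMc99} S. Keel and J. McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. 140 (1999).

\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[LZ25]{LZ25} C. Li and Z. Zhou, \emph{Minimal log discrepancy and orbifold curves}, preprint, 2025.

\bibitem[Mon16]{Mon16} P. Montero, \emph{On singular Fano varieties with a divisor of Picard number one}, arXiv preprint, 2016.

\bibitem[OAI26]{OAI26} OpenAI, \emph{The generalized Mukai conjecture}, preprint, September 2026, \texttt{github.com/openai/math}.

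\bibitem[Sho02]{Sho02} V. V. Shokurov, \emph{Letters of a bi-rationalist IV. Geometry of log flips}, in Algebraic geometry, de Gruyter, 2002.

\bibitem[Tsu06]{Tsu06} T. Tsukioka, \emph{Classification of Fano manifolds containing a negative divisor isomorphic to projective space}, Geom. Dedicata 123 (2006).

\bibitem[VF26]{VF26} \emph{Very free curves on smooth open varieties}, arXiv:2612.40710.

\bibitem[Xu26]{Xu26} Z. Xu, \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\end{thebibliography}

\end{document}
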